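\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=magenta,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\UP}{\mathsf{UP}}
\newcommand{\Ppoly}{\mathsf{P}/\mathrm{poly}}
\newcommand{\NPpoly}{\mathsf{NP}/\mathrm{poly}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Surv}{\mathrm{Surv}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
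\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\Ex}{\mathop{\mathbb{E}}}

\title{No Witness or Many:\\ The Optimality of Valiant--Vazirani Isolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An \emph{isolation procedure} takes a satisfiable circuit with $n$ inputs and discards some of its satisfying assignments, in the hope that exactly one is left. The procedure of Valiant and Vazirani (1986) succeeds with probability $\Omega(1/n)$. Dell, Kabanets, van Melkebeek, and Watanabe (2013) asked whether this can be improved. They showed that success probability above $2/3$ collapses the polynomial hierarchy, and Ben Daniel (2026) extended this to every positive constant.

Our main result is that success probability $n^{-1+\eps}$, for any constant $\eps>0$, already implies $\coNP\subseteq\NPpoly$. This holds even if the procedure is non-uniform, may introduce auxiliary variables, and only has to handle $4$-CNFs. We also prove the following.
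\begin{itemize}
\item Under the non-uniform Exponential Time Hypothesis, the best success probability in the Valiant--Vazirani model is exactly $\Theta(1/n)$.
\item Unless $\coNP\subseteq\NPpoly$, every efficient procedure has inputs on which, with probability $1-kn^{-1+\eps}$, the surviving assignments either are absent or \emph{shatter} $k$ variables.
\item When auxiliary variables are allowed, isolation with probability $n^{-1+\eps}$, isolation with probability $1$, and $\coNP\subseteq\NPpoly$ are all equivalent.
\end{itemize}
The proof compares consecutive levels of a long chain of nested subcubes of witnesses. The extension to shattering uses Pajor's lemma, following Li, Ren, and Zhong (2026).
\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{witness isolation} problem is the following. Given a circuit $C$ with $n$ inputs, produce a circuit $C'$ such that every solution of $C'$ is a solution of $C$, and such that $C'$ has exactly one solution whenever $C$ has any. Valiant and Vazirani~\cite{VV86} gave a randomized polynomial-time procedure that achieves this with probability $\Omega(1/n)$. Their lemma is the reason why satisfiability remains hard on instances with at most one solution, and it is the first step in the proof of Toda's theorem~\cite{Tod91}.

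The factor $1/n$ has a simple origin. The procedure guesses the logarithm of the number of solutions and adds that many random parity constraints. There are about $n$ possible guesses, and only a constant number of them are useful. Applications of the lemma inherit this loss.

\begin{example}[Lists]
To obtain a list of circuits that probably contains a uniquely satisfiable one, we run the procedure $\Theta(n)$ times. Conversely, a method that produces such a list of length $\ell$ isolates with probability $\Omega(1/\ell)$, since we can output a random entry.
\end{example}

\begin{example}[Finding a witness with parallel queries]
The bits of a unique solution can be read off with $n$ non-adaptive $\NP$ queries. Doing so for every entry of the list gives the search-to-decision reduction of Ben-David, Chor, Goldreich, and Luby~\cite{BCGL92}, which makes $O(n^2)$ parallel queries. Isolation with probability $n^{-1+\eps}$ would reduce this to $O(n^{2-\eps})$.
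\end{example}

\subsection{Is the Isolation Probability Improvable?}

Dell, Kabanets, van Melkebeek, and Watanabe~\cite{DKMW13} asked whether a procedure that is free to inspect $C$ can do better. If $\mathsf{P}=\NP$ then it can isolate with certainty, so any negative answer has to be conditional. Earlier work gives two kinds of evidence.

\paragraph{Black-box procedures.} For a natural class of procedures that do not inspect $C$, the success probability is $O(1/n)$~\cite{DKMW13}. Kawachi, Rossman, and Watanabe~\cite{KRW17} proved a related $\Omega(n^2)$ bound for black-box witness finding. These bounds are tight, but they do not apply to procedures that exploit the description of $C$.

\paragraph{General procedures with large success probability.} Hemaspaandra, Naik, Ogihara, and Selman~\cite{HNOS96} showed that the polynomial hierarchy collapses if a nondeterministic machine can always single out one solution; see also~\cite{NRRS98}. Dell et al.~\cite{DKMW13} showed that non-uniform isolation with probability above $2/3$ is equivalent to $\NP\subseteq\Ppoly$. Both arguments go back to Ko's work on selective sets~\cite{Ko83}. Recently, Ben Daniel~\cite{BD26} derived $\NP\subseteq\Ppoly$ from any constant success probability. Limits on isolation have also been approached through obfuscation; see the references in~\cite{BD26}.

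\medskip
We are not aware of any result that derives a collapse of the polynomial hierarchy from a success probability of $n^{-\Omega(1)}$. This leaves open nearly the whole range above the Valiant--Vazirani bound.

\begin{question}\label{q:main}
Can an efficient procedure isolate a witness with probability $1/\sqrt n$? With probability $\omega(1/n)$?
\end{question}

\subsection{Our Results}

Our lower bounds apply to \emph{pruning procedures}. These are non-uniform randomized polynomial-time algorithms that map $C(x)$ to a circuit $C'(x,y)$. The \emph{survivors} are the strings $x$ for which $C'(x,\cdot)$ is satisfiable, and every survivor must be a solution of $C$. The procedure \emph{isolates} if there is exactly one survivor. It is \emph{plain} if it uses no auxiliary variables $y$, as in~\cite{VV86,DKMW13}.

\subsubsection{The Exponent Cannot Be Improved}

\begin{theorem}[Main]\label{thm:main}
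Let $\eps>0$. Suppose that, for all large $n$, some fixed pruning procedure isolates with probability at least $n^{-1+\eps}$ on every satisfiable $4$-CNF with $n$ variables. Then $\coNP\subseteq\NPpoly$, and hence the polynomial hierarchy collapses.
\end{theorem}

\begin{proof}[Proof Idea]
Take $r$ pairs of random formulas with $m$ variables each. Let $\Phi$ ask for a choice of one formula from each pair, together with solutions of the chosen formulas. The choices form an $r$-bit \emph{label}. Suppose both formulas are satisfiable in $j$ of the pairs, and exactly one is satisfiable in each of the others. Then the labels of solutions form a subcube of dimension $j$. Let $\alpha_j$ be the probability that some solution survives.

Pick one formula $\varphi$ at random from the $j$-th pair, and ask whether some survivor does not use $\varphi$. An isolated survivor uses $\varphi$ half of the time. So if the procedure isolates with probability $p$, the answer is ``yes'' with probability at most $\alpha_j-p/2$. Had $\varphi$ been unsatisfiable, the dimension would have been $j-1$ and no solution would have used $\varphi$. The answer would then have been ``yes'' with probability $\alpha_{j-1}$.

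The numbers $\alpha_j$ lie in $[0,1]$. If $r\gg1/p$, then $\alpha_j<\alpha_{j-1}+p/4$ for some $j$. At this level, ``yes'' is noticeably \emph{more} likely when $\varphi$ is unsatisfiable. But a ``yes'' has a short certificate, namely the survivor. We therefore have a nondeterministic test that is biased towards unsatisfiable formulas, and the minimax theorem turns such tests into a proof system. Since $\Phi$ has $n=r(m+1)$ variables, we can afford $r\gg1/p$ whenever $pn\gg m$.
\end{proof}

\subsubsection{Abstraction: Pruning Cannot Prevent Shattering}

Li, Ren, and Zhong~\cite{LRZ26} found proof complexity generators inside any demi-bits generator by observing that a dense set of strings shatters many sets of coordinates. They also use the contrapositive. An algorithm that prevents shattering on small windows leaves many patterns on a larger window uncovered, and a nondeterministic refuter can take advantage of this~\cite[Section 5]{LRZ26}.

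Isolation is an extreme way of preventing shattering, because a nonempty set is a singleton exactly when it shatters no coordinate. Call a set \emph{$k$-thin} if it is nonempty and shatters no $k$ coordinates. This includes nonempty sets with fewer than $2^k$ elements, and nonempty sets of Hamming diameter less than $k$. By Pajor's lemma, a $k$-thin set misses a random pattern on any $2k$ coordinates with probability at least $1/2$. This is the only property of isolation that our argument uses, so it proves the following.

\begin{theorem}[No Witness or Many]\label{thm:thin}
Assume $\coNP\not\subseteq\NPpoly$. Fix a pruning procedure, a constant $\eps>0$, and an integer function $k=k(n)\ge1$. For infinitely many $n$ there is a satisfiable $4$-CNF with $n$ variables on which, with probability at least $1-kn^{-1+\eps}$, the set of survivors either is empty or shatters $k$ variables.
\end{theorem}

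Theorem~\ref{thm:main} is the case $k=1$, in which Pajor's lemma is immediate. For larger $k$ the theorem says, for example, that no procedure can leave between $1$ and $2^{n^{0.99}}$ solutions with constant probability.

\subsubsection{The Exact Order of the Success Probability}

Random parity constraints leave a $k$-thin set with probability $\Omega(k/n)$ (Proposition~\ref{prop:upper}). Under exponential hardness assumptions, this is optimal up to a constant factor.

\begin{theorem}[Informal; see Theorems~\ref{thm:sharp} and~\ref{thm:plain}]\label{thm:exact}
Under the non-uniform Exponential Time Hypothesis (ETH), every plain pruning procedure has satisfiable inputs on which it leaves a $k$-thin set with probability only $O(k/n)$. Under the nondeterministic form of the hypothesis, the same holds for every pruning procedure, already on CNFs with $n^3$ clauses.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:exact} answer both parts of Question~\ref{q:main} in the negative, under the stated assumptions.

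\paragraph{Sources of the ideas.} The shattering step, needed only for $k>1$, is the one from~\cite{LRZ26}. The intuition that one filter can isolate at only a few scales underlies the black-box bounds of~\cite{DKMW13,KRW17}. Tests that must be biased in one specified direction are those of Rudich's super-bits~\cite{Rud97}. Extracting advice from the minimax theorem follows Lipton and Young~\cite{LY94} and Drucker~\cite{Dru15}. What we add is the chain of subcubes. It packs $n^{1-\eps}$ scales into a formula of polynomial size, and it lets us compare consecutive scales through a single $\NP$ event. In particular, we never have to verify that a survivor is unique.

\subsection{Interlude: Why Is the Collapse Nondeterministic?}

The conclusion of Theorem~\ref{thm:main} is weaker than the conclusion $\NP\subseteq\Ppoly$ that~\cite{DKMW13,BD26} draw from a stronger hypothesis. The reason is that our test searches for a survivor among exponentially many labels. For general pruning procedures, the conclusion is best possible.

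\begin{theorem}\label{thm:equiv}
For every $\eps\in(0,1)$, the following are equivalent:
\begin{enumerate}
\item $\coNP\subseteq\NPpoly$.
\item Some pruning procedure isolates with probability $1$ on all satisfiable circuits.
\item Some pruning procedure isolates with probability at least $n^{-1+\eps}$ on all satisfiable circuits with $n$ inputs, for all large $n$.
\end{enumerate}
\end{theorem}

We leave two questions open. First, we do not know whether a \emph{plain} procedure with success probability $n^{-1+\eps}$ implies $\NP\subseteq\Ppoly$. Second, our results do not cover reductions to unique satisfiability whose witnesses cannot be mapped back to witnesses of the input. A collapse from such reductions would in particular be a collapse from $\NP=\UP$.

\section{Preliminaries}

We write $\Sol(C)\subseteq\bits^n$ for the set of satisfying assignments of a circuit $C$ with $n$ inputs, and we assume that the description of $C$ has length at least $n$. A $3$-CNF on $m$ variables is encoded by $8m^3$ bits, one for each ordered triple of literals. Logarithms are in base $2$.

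\subsection{Pruning Procedures}

\begin{definition}[Pruning Procedures]
A \emph{pruning procedure} is a randomized polynomial-time algorithm $\calA$, with polynomial advice depending on the input length, that maps a circuit $C(x)$ to a circuit $C'(x,y)$. For every $C$ and every outcome of the coins, the set
\[\Surv(C):=\{x:\exists y\ C'(x,y)=1\}\]
must be contained in $\Sol(C)$. We call $\calA$ \emph{plain} if $y$ is always empty.
\end{definition}

Note that $\Surv(C)$ is a random set. The definition also covers a reduction that outputs a circuit $D(y)$ on new variables together with a circuit $g$ mapping $\Sol(D)$ into $\Sol(C)$: take $C'(x,y)=D(y)\wedge[g(y)=x]$.

For $S\subseteq\bits^n$ and $I\subseteq[n]$, let $S|_I=\{x|_I:x\in S\}$. The set $S$ \emph{shatters} $I$ if $S|_I=\bits^I$.

\begin{definition}[Thinning]
A set $S\subseteq\bits^n$ is \emph{$k$-thin} if $S\neq\emptyset$ and $S$ shatters no set of $k$ coordinates. A pruning procedure is \emph{$(k,p)$-thinning} on a class of circuits if $\Pr[\Surv(C)\text{ is $k$-thin}]\ge p$ for every satisfiable $C$ in the class.
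\end{definition}

Thus ``$(1,p)$-thinning'' means ``isolating with probability at least $p$''.

\subsection{Hardness Assumptions}

A nondeterministic circuit accepts an input if some setting of its guess bits makes it output $1$. We have $\coNP\subseteq\NPpoly$ if and only if the unsatisfiable $3$-CNFs are recognized by nondeterministic circuits of polynomial size. In that case the polynomial hierarchy collapses to its third level~\cite{Yap83}.

The next two assumptions are used only for Theorem~\ref{thm:exact}. They are non-uniform, almost-everywhere forms of ETH~\cite{IP01} and of its nondeterministic analogue (cf.~\cite{CGIMPS16}).

\begin{assumption}[Non-uniform ETH]\label{ass:eth}
There is $\gamma>0$ such that, for all large $m$, every circuit deciding the satisfiability of $3$-CNFs on $m$ variables has size at least $2^{\gamma m}$.
\end{assumption}

\begin{assumption}[Non-uniform Nondeterministic ETH]\label{ass:neth}
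There is $\gamma>0$ such that, for all large $m$, every nondeterministic circuit accepting exactly the unsatisfiable $3$-CNFs on $m$ variables has size at least $2^{\gamma m}$.
\end{assumption}

\subsection{Useful Results}

\begin{lemma}[Pajor's Lemma~\cite{Paj85}; see also~\cite{Sau72,She72,VC71}]\label{lem:pajor}
Every $H\subseteq\bits^d$ shatters at least $|H|$ subsets of $[d]$.
\end{lemma}

\begin{theorem}[\cite{VV86}]\label{thm:vv}
There is a plain pruning procedure, using no advice, that isolates with probability $\Omega(1/n)$ on every satisfiable circuit with $n$ inputs.
\end{theorem}

We also use von Neumann's minimax theorem for finite zero-sum games, and Hoeffding's inequality: the average of $M$ independent $\{0,1\}$-valued random variables differs from its expectation by $\delta$ or more with probability at most $2e^{-2\delta^2M}$.

\section{Formulas with a Hidden Subcube of Witnesses}\label{sec:construction}

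Throughout this section, fix positive integers $n,m,\tau,r,k$ with $r(m+\tau)\le n$, and put
\[R:=r\tau,\qquad T:=r2^\tau,\qquad J:=\lfloor R/(2k)\rfloor.\]
For Theorem~\ref{thm:main} it suffices to think of $\tau=k=1$. Larger values of $\tau$ are needed to remove the factor $n^\eps$.

\subsection{The Construction}

Split an assignment $x\in\bits^n$ as
\[x=\bigl(u^{(1)},\dots,u^{(r)},\ w^{(1)},\dots,w^{(r)},\ v\bigr),\]
where $u^{(i)}\in\bits^\tau$, $w^{(i)}\in\bits^m$, and $v$ consists of the remaining bits, if any. The first $R$ bits $u=(u^{(1)},\dots,u^{(r)})$ are the \emph{label} of $x$.

A \emph{slot} is a pair $(i,a)\in[r]\times\bits^\tau$, so there are $T$ slots. A \emph{filling} places a circuit $\varphi_{i,a}$ with $m$ inputs in each slot. It defines the \emph{composed circuit}
\[\Phi(x):=[v=0]\ \wedge\ \bigwedge_{(i,a)}\Bigl([u^{(i)}\ne a]\ \vee\ \varphi_{i,a}(w^{(i)})\Bigr).\]

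\begin{fact}\label{fact:compose}
An assignment $x$ satisfies $\Phi$ if and only if $v=0$ and $w^{(i)}\in\Sol(\varphi_{i,u^{(i)}})$ for every $i\in[r]$. If all slots hold $3$-CNFs, then $\Phi$ can be written as a CNF of width at most $\tau+3$ with at most $8m^3T+n$ clauses.
\end{fact}
\begin{proof}
The first statement is immediate. For the second, $[u^{(i)}\ne a]$ is a disjunction of $\tau$ literals, which we add to each clause of $\varphi_{i,a}$. The condition $v=0$ is a set of unit clauses.
\end{proof}

When the slots hold $3$-CNFs, we always write $\Phi$ in this CNF form.

\paragraph{The chain.} For $z\in\bits^R$ and $0\le j\le J$, define the subcube
\[Q_j(z):=\{u\in\bits^R:\ u_t=z_t\text{ for all }t>2kj\}.\]
Then $\{z\}=Q_0(z)\subset Q_1(z)\subset\dots\subset Q_J(z)$. For $j\ge1$, we pass from $Q_j(z)$ to $Q_{j-1}(z)$ by requiring agreement with $z$ on the \emph{window}
\[W_j:=\{2k(j-1)+1,\dots,2kj\}.\]

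Being a subcube, $Q_j(z)$ is a product $Q_j^{(1)}(z)\times\dots\times Q_j^{(r)}(z)$ of subsets of $\bits^\tau$. The \emph{level} of a slot $(i,a)$ with respect to $z$ is the least $j$ with $a\in Q_j^{(i)}(z)$, and is $\infty$ if there is no such $j$. We record two consequences of these definitions.

\begin{fact}\label{fact:levels}
The set of slots of level at most $j$ depends only on the bits $z_t$ with $t>2kj$. If exactly these slots hold satisfiable circuits, then the set of labels of solutions of $\Phi$ is $Q_j(z)$. In particular, $\Phi$ is satisfiable.
\end{fact}

\subsection{Thin Sets Miss Random Patterns}

\begin{lemma}\label{lem:window}
Let $S\subseteq\bits^n$ be $k$-thin and let $W\subseteq[n]$ have size $2k$. Then a uniformly random string in $\bits^W$ belongs to $S|_W$ with probability at most $1/2$.
\end{lemma}
\begin{proof}
Every subset of $W$ shattered by $S|_W$ is shattered by $S$, and so has fewer than $k$ elements. By Lemma~\ref{lem:pajor}, $|S|_W|\le\sum_{i<k}\binom{2k}{i}\le2^{2k-1}$.
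\end{proof}

Let $\calD_1$ be a distribution over satisfiable circuits with $m$ inputs, and let $\calD_0$ be a distribution over unsatisfiable ones. Draw $z\in\bits^R$ uniformly. For $0\le j\le J$, let $\Phi_j$ be the composed circuit whose slots are filled independently, from $\calD_1$ if their level is at most $j$ and from $\calD_0$ otherwise. Given a pruning procedure $\calA$, define
\begin{align*}
\alpha_j&:=\Pr[\Surv(\Phi_j)\ne\emptyset] &&(0\le j\le J),\\
\beta_j&:=\Pr[\text{some element of }\Surv(\Phi_j)\text{ has its label in }Q_{j-1}(z)] &&(1\le j\le J).
\end{align*}
The probabilities are over $z$, the filling, and the coins of $\calA$.

\begin{lemma}\label{lem:gap}
Let $0<p\le1$ and $Rp\ge10k$. Suppose $\calA$ is $(k,p)$-thinning on the circuits composed from the supports of $\calD_0$ and $\calD_1$. Then
\[\sum_{j=1}^J(\alpha_{j-1}-\beta_j)\ge1.\]
\end{lemma}
\begin{proof}
Fix $j\ge1$. Condition on the bits $z_t$ with $t>2kj$, on the filling, and on the coins of $\calA$. This determines $S:=\Surv(\Phi_j)$. By Fact~\ref{fact:levels}, the filling is independent of $z|_{W_j}$, so $z|_{W_j}$ is still uniform.

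The event defining $\beta_j$ implies $z|_{W_j}\in S|_{W_j}$. Its conditional probability is therefore $0$ if $S$ is empty, and at most $1/2$ if $S$ is $k$-thin, by Lemma~\ref{lem:window}. Since $\Phi_j$ is always satisfiable, $S$ is $k$-thin with probability at least $p$. Hence
\[\beta_j\le\Pr[S\ne\emptyset]-\tfrac12\Pr[S\text{ is $k$-thin}]\le\alpha_j-p/2.\]

Next, $J\ge R/(2k)-1\ge5/p-1\ge4/p$. Summing over $j$ gives
\[\sum_{j=1}^J(\alpha_{j-1}-\beta_j)\ \ge\ \alpha_0-\alpha_J+\frac{Jp}{2}\ \ge\ -1+2\ =\ 1.\qedhere\]
\end{proof}

\section{Hardness of Isolation}\label{sec:hardness}

We now show that a thinning procedure yields short refutations. All of our lower bounds are instances of the following theorem.

\begin{theorem}\label{thm:general}
Let $\calA$ be a pruning procedure. Let $n,m,\tau,r,k$ be positive integers and let $0<p\le1$, with
\[r(m+\tau)\le n\qquad\text{and}\qquad r\tau p\ge10k.\]
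Let $\calY$ be a nonempty set of satisfiable circuits and $\calU$ a nonempty set of unsatisfiable circuits, all with $m$ inputs and $s$-bit descriptions. Suppose that $\calA$ is $(k,p)$-thinning on the circuits composed from members of $\calY\cup\calU$. Then:
\begin{enumerate}
\item Some nondeterministic circuit of size $(n2^\tau s)^{O(1)}$ accepts every member of $\calU$ and rejects every member of $\calY$.
\item If $\calA$ is plain and every member of $\calY$ has exactly one solution, then some deterministic circuit of size $2^{r\tau}(n2^\tau s)^{O(1)}$ does the same.
\end{enumerate}
The constants in the exponents depend only on $\calA$.
\end{theorem}

\begin{proof}
We keep the notation of Section~\ref{sec:construction}. A \emph{test} $N$ is specified by
\begin{itemize}
\item a string $z\in\bits^R$, an index $j\in[J]$, and a slot $e$ of level $j$ with respect to $z$;
\item a member of $\calY\cup\calU$ for each slot other than $e$, where every slot of level less than $j$ receives a member of $\calY$;
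\item a sequence of coins for $\calA$.
\end{itemize}
On input $\varphi\in\calY\cup\calU$, the test places $\varphi$ in slot $e$, forms the composed circuit $\Phi$, and runs $\calA$ on $\Phi$ with the given coins. We set $N(\varphi)=1$ if some survivor has its label in $Q_{j-1}(z)$, and $N(\varphi)=0$ otherwise. There are finitely many tests, because $\calA$ uses a bounded number of coins on these inputs.

\begin{claim}[Tests are small]\label{claim:small}
Each test is computed on $\calY\cup\calU$ by a nondeterministic circuit of size $(n2^\tau s)^{O(1)}$. Under the hypotheses of Item~2, it is computed on $\calY\cup\calU$ by a deterministic circuit of size $2^R(n2^\tau s)^{O(1)}$.
\end{claim}
\begin{proof}
The description of $\Phi$ has length $(n2^\tau s)^{O(1)}$. We hardwire the specification of the test, together with the advice of $\calA$ for all lengths up to this bound. A circuit of the stated size can then compute the output $C'$ of $\calA$ from $\varphi$. The nondeterministic circuit guesses $(x,y)$ and checks that $C'(x,y)=1$ and that the label of $x$ lies in $Q_{j-1}(z)$.

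For Item~2, consider a label $u\in Q_{j-1}(z)$. Each slot $(i,u^{(i)})$ has level less than $j$. It is therefore different from $e$ and holds a fixed circuit with exactly one solution. By Fact~\ref{fact:compose}, $\Phi$ has exactly one solution $x_u$ with label $u$, and $x_u$ does not depend on $\varphi$. Survivors are solutions of $\Phi$, so
\[N(\varphi)=\bigvee_{u\in Q_{j-1}(z)}C'(x_u).\]
We hardwire the at most $2^R$ strings $x_u$ and evaluate $C'$ on each of them.
\end{proof}

\begin{claim}[Some test favors unsatisfiable circuits]\label{claim:bias}
For all distributions $\calD_0$ on $\calU$ and $\calD_1$ on $\calY$, there is a test $N$ with
\[\Ex_{\varphi\gets\calD_0}[N(\varphi)]-\Ex_{\varphi\gets\calD_1}[N(\varphi)]\ge1/T.\]
\end{claim}
\begin{proof}
Fix $z$ and $j\in[J]$, and list the slots of level exactly $j$ as $e_1,\dots,e_h$, where $h=h(z,j)$. For $0\le g\le h$, consider the following experiment. Fill the slots of level less than $j$ and the slots $e_1,\dots,e_g$ from $\calD_1$, fill all other slots from $\calD_0$, and run $\calA$ on the composed circuit. All choices are independent. Let $\pi(z,j,g)$ be the probability that some survivor has its label in $Q_{j-1}(z)$.

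When $g=h$, the composed circuit is distributed as $\Phi_j$ given $z$, so $\Ex_z[\pi(z,j,h)]=\beta_j$. When $g=0$, it is distributed as $\Phi_{j-1}$ given $z$. By Fact~\ref{fact:levels}, \emph{every} solution of $\Phi_{j-1}$ has its label in $Q_{j-1}(z)$, and hence so does every survivor. Thus $\Ex_z[\pi(z,j,0)]=\alpha_{j-1}$. Lemma~\ref{lem:gap} now gives
\[\Ex_z\Biggl[\sum_{j=1}^J\ \sum_{g=1}^{h(z,j)}\bigl(\pi(z,j,g-1)-\pi(z,j,g)\bigr)\Biggr]=\sum_{j=1}^J(\alpha_{j-1}-\beta_j)\ge1.\]
For each $z$ the double sum has at most $T$ terms, since each slot has only one level. So there are $z,j,g$ with
\[\pi(z,j,g-1)-\pi(z,j,g)\ge1/T.\]

These two experiments differ only in slot $e_g$, which is drawn from $\calD_0$ in the first and from $\calD_1$ in the second. By averaging, we can fix the contents of the other slots and the coins of $\calA$ so that the difference remains at least $1/T$. These choices specify the required test, with $e=e_g$.
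\end{proof}

Now consider the zero-sum game in which one player picks a test $N$, the other picks a pair $(\varphi_0,\varphi_1)\in\calU\times\calY$, and the first player receives $N(\varphi_0)-N(\varphi_1)$. The expected payoff against a distribution over pairs depends only on its two marginals. By Claim~\ref{claim:bias} and the minimax theorem, there is a distribution over tests such that $f(\varphi):=\Ex_N[N(\varphi)]$ satisfies
\[f(\varphi_0)-f(\varphi_1)\ge1/T\qquad\text{for all }\varphi_0\in\calU\text{ and }\varphi_1\in\calY.\]

Put $\theta:=\max_{\varphi_1\in\calY}f(\varphi_1)+1/(2T)$, and draw $M:=2T^2(s+2)$ independent tests $N_1,\dots,N_M$ from this distribution. For a fixed $\varphi$, Hoeffding's inequality shows that $\frac1M\sum_iN_i(\varphi)$ differs from $f(\varphi)$ by $1/(2T)$ or more with probability at most $2e^{-(s+2)}<2^{-s}$. There are at most $2^s$ circuits $\varphi$, so some choice of the tests has no such deviation. For this choice,
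\[\sum_{i=1}^MN_i(\varphi)>\theta M\ \text{ for all }\varphi\in\calU,\qquad\sum_{i=1}^MN_i(\varphi)<\theta M\ \text{ for all }\varphi\in\calY.\]

The final circuit accepts if more than $\theta M$ of the tests accept. In the nondeterministic case it guesses one certificate for each test and counts the valid ones, and this count can never exceed $\sum_iN_i(\varphi)$. The size bounds follow from Claim~\ref{claim:small} and $T\le n2^\tau$.
\end{proof}

\subsection{Inverse-Polynomial Success Probability}

Here we take $\tau=1$ and use many blocks.

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Suppose the conclusion fails for a procedure $\calA$. Then for all large $n$, the procedure is $(k,p)$-thinning on CNFs of width at most $4$ with $n$ variables, where $p=kn^{-1+\eps}$. In particular $p\le1$, and hence $\eps\le1$.

Given a large $m$, let $\calY$ and $\calU$ be the satisfiable and the unsatisfiable $3$-CNFs on $m$ variables, so that $s=8m^3$. Set
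\[n:=\lceil m^{2/\eps}\rceil,\qquad\tau:=1,\qquad r:=\lfloor n/(m+1)\rfloor.\]
Since $n\ge m+1$, we have $r\ge n/(2(m+1))$. Therefore
\[r\tau p\ \ge\ \frac{kn^\eps}{2(m+1)}\ \ge\ \frac{km^2}{2(m+1)}\ \ge\ 10k.\]
By Fact~\ref{fact:compose}, the composed circuits are CNFs of width at most $4$. Item~1 of Theorem~\ref{thm:general} gives a nondeterministic circuit of size $\poly(m)$ that accepts exactly the unsatisfiable $3$-CNFs on $m$ variables. Hence $\coNP\subseteq\NPpoly$, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The hypothesis says that the procedure is $(1,n^{-1+\eps})$-thinning on these CNFs for all large $n$. The preceding argument with $k=1$ gives $\coNP\subseteq\NPpoly$.
\end{proof}

\subsection{The Exact Order for General Procedures}

The loss of $n^\eps$ above comes from spending $m$ witness bits on each label bit. Under exponential hardness we can take $m=O(\log n)$ and $\tau\approx\log n$. The label is then a constant fraction of the assignment.

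\begin{theorem}\label{thm:sharp}
Under Assumption~\ref{ass:neth}, for every pruning procedure $\calA$ there is a constant $c$ such that the following holds for all large $n$ and all $k\ge1$. Some satisfiable CNF $\Phi$ with $n$ variables and at most $n^3$ clauses has
\[\Pr[\Surv(\Phi)\text{ is $k$-thin}]<ck/n.\]
\end{theorem}
\begin{proof}
Choose a constant $a$, depending only on $\calA$, such that the circuit in Item~1 of Theorem~\ref{thm:general} has size at most $n^a$ whenever $n$ is large, $2^\tau\le2n$, and $s\le n$. Fix an integer $\Lambda>a/\gamma$ and put $c:=20(\Lambda+1)$. For large $n$, set
\[\tau:=\lceil\log n\rceil,\qquad m:=\Lambda\tau,\qquad r:=\lfloor n/(m+\tau)\rfloor,\qquad p:=ck/n.\]
If $p>1$ there is nothing to prove, so assume $p\le1$. We have $r\tau\ge n/(2(\Lambda+1))$, and hence $r\tau p\ge10k$.

Let $\calY$ and $\calU$ be the satisfiable and the unsatisfiable $3$-CNFs on $m$ variables, so that $s=8m^3\le n$. The composed circuits are CNFs with at most $8m^3\cdot2n^2/(m+\tau)+n\le n^3$ clauses. If the conclusion failed, $\calA$ would be $(k,p)$-thinning on them. Theorem~\ref{thm:general} would then give a nondeterministic circuit for $\calU$ of size at most $n^a<n^{\gamma\Lambda}\le2^{\gamma m}$. This contradicts Assumption~\ref{ass:neth}.
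\end{proof}

\subsection{The Exact Order for Plain Procedures}

For plain procedures we can use a single block and enumerate its labels. This removes the nondeterminism, at the price of composed circuits whose size is exponential in $k/p$.

\begin{theorem}\label{thm:plain}
Let $\calA$ be a plain pruning procedure that is $(k,p)$-thinning on all circuits with $n\ge2$ inputs, where $p>0$. Then the satisfiability of $3$-CNFs on $\lfloor n/2\rfloor$ variables can be decided by a circuit of size
\[2^{O(k/p)}\cdot\poly(n),\]
where the constants depend only on $\calA$. In particular, Assumption~\ref{ass:eth} implies $p=O(k/n)$.
\end{theorem}
\begin{proof}
Let $m:=\lfloor n/2\rfloor$ and $\tau:=\lceil10k/p\rceil$. If $\tau>m$, exhaustive search meets the size bound. Otherwise $m+\tau\le n$, and we take $r:=1$.

Choose $s=\poly(m)$ so that the outputs of the procedure in Theorem~\ref{thm:vv}, on $3$-CNFs with $m$ variables, can be described with $s$ bits. Among the circuits with $m$ inputs and $s$-bit descriptions, let $\calY$ consist of those with exactly one solution, and let $\calU$ consist of those with none. Item~2 of Theorem~\ref{thm:general} gives a deterministic circuit $D$ of size $2^{O(\tau)}\poly(n)$ that accepts all of $\calU$ and rejects all of $\calY$.

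Given a $3$-CNF $\psi$, run the Valiant--Vazirani procedure $O(m^4)$ times, and declare $\psi$ satisfiable if $D$ rejects one of the outputs. If $\psi$ is unsatisfiable, then every output lies in $\calU$ and the answer is correct. If $\psi$ is satisfiable, then some output lies in $\calY$ except with probability less than $2^{-8m^3}$. By a union bound over all $\psi$, one fixed sequence of coins is correct on every input, and we hardwire it.

For the last statement, Assumption~\ref{ass:eth} gives $2^{O(k/p)}\poly(n)\ge2^{\gamma\lfloor n/2\rfloor}$ for large $n$, so $k/p=\Omega(n)$.
\end{proof}

With $k=1$ and $p=\Omega(1/\log n)$, Theorem~\ref{thm:plain} yields $\NP\subseteq\Ppoly$. For constant $p$ this is the result of~\cite{DKMW13,BD26}, and we claim no priority for slowly decreasing $p$, which those methods may also reach.

\medskip
Finally, the dependence on $k$ in Theorems~\ref{thm:sharp} and~\ref{thm:plain} is the right one. The following is a routine variant of~\cite{VV86}, proved in Appendix~\ref{app:upper}.

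\begin{proposition}\label{prop:upper}
For $1\le k\le n$, there is a plain pruning procedure that leaves between $1$ and $2^k-1$ survivors with probability $\Omega(k/n)$ on every satisfiable circuit with $n$ inputs.
\end{proposition}

\section*{AI Disclosure}
This paper, including its proofs, was written by an AI system (Claude). It has not been refereed.

\appendix

\section{Omitted Proofs}

\subsection{Proof of Theorem~\ref{thm:equiv}}

The implication $(2)\Rightarrow(3)$ is trivial, and $(3)\Rightarrow(1)$ follows from Theorem~\ref{thm:main}.

For $(1)\Rightarrow(2)$, consider the language of pairs $(C,x)$ such that $x$ is the lexicographically least solution of $C$. It lies in $\coNP$, so by (1) it has a polynomial-time verifier $V(C,x,y)$ with polynomial advice. On input $C$, the procedure outputs the circuit $C'(x,y):=V(C,x,y)$, with $C$ and the advice hardwired. If $C$ is satisfiable, its least solution is the only survivor. Otherwise there are no survivors. \qed

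\subsection{Proof of Proposition~\ref{prop:upper}}\label{app:upper}

For $k\le4$, use Theorem~\ref{thm:vv}. For $k\ge5$, choose an integer $d\in[-k,n]$ so that each value has probability $\Omega(1/n)$. If $d\le0$, output $C$. Otherwise output $C(x)\wedge[h(x)=0]$, where $h:\mathbb F_2^n\to\mathbb F_2^d$ is a uniformly random affine map.

Let $\mu:=|\Sol(C)|\cdot2^{-d}$, and call $d$ \emph{good} if $4\le\mu\le2^{k-2}$. There are at least $k-4$ good integers, and they all lie in $[-k,n]$ because $1\le|\Sol(C)|\le2^n$. Let $X$ be the number of survivors.

If $d\le0$ is good, then $1\le X=|\Sol(C)|\le\mu<2^k$. If $d>0$ is good, then $X$ is a sum of pairwise independent indicators with total expectation $\mu$. Chebyshev's inequality gives $\Pr[X=0]\le1/\mu\le1/4$, and Markov's inequality gives $\Pr[X\ge2^k]\le1/4$. So each good $d$ succeeds with probability at least $1/2$, and the total success probability is $\Omega((k-4)/n)=\Omega(k/n)$. \qed

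\end{document}
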